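\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\CA}{\mathcal A}
\newcommand{\CF}{\mathcal F}
\newcommand{\CS}{\mathcal S}
\newcommand{\CY}{\mathcal Y}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Speh}{\mathrm{Speh}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\simi}{\mathrm{sim}}
\newcommand{\bs}{\backslash}
\newcommand{\Cc}{C_c^\infty}
\newcommand{\bchi}{\boldsymbol\chi}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
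\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title[The Ginzburg-Rallis model: the generic case]{Multiplicity One and Epsilon Dichotomy for the Ginzburg-Rallis Model: the generic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every generic Vogan packet of $\GL_6$ over a local field of characteristic zero contains exactly one representation with a Ginzburg-Rallis model, and that the exterior cube root number determines which one. The main step is a factorization of a theta lift to $\mathrm{GSO}(2,2)$, which links the model to the Rankin-Selberg integral of Ginzburg and Rallis.
\end{abstract}
\maketitle

\section{Introduction and Main Result}
\subsection{Main results}
Let $F$ be a local field of characteristic zero and $\psi$ a nontrivial additive character of $F$. In $G=\GL_6(F)$ let $P=MU$ be the upper parabolic subgroup of type $(2,2,2)$, let $H_0$ be the diagonal copy of $\GL_2(F)$ in $M$, and put $H=H_0\ltimes U$. A character $\chi$ of $F^\times$ defines a character $\theta$ of $H$ by
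\[
\theta(hu)=\chi(\det h)\xi(u),\qquad
\xi\begin{pmatrix}1&X&Z\\&1&Y\\&&1\end{pmatrix}=\psi(\tr X+\tr Y).
\]
For a representation $\pi$ of $G$ with central character $\chi^2$, the multiplicity of the Ginzburg-Rallis model \cite{GR} is $m(\pi)=\dim\Hom_H(\pi,\theta)$. If $F\ne\BC$, let $D$ be the quaternion division algebra over $F$. Using the reduced norm and trace, the same definition applies to $\GL_3(D)$.

Put $\nu=|\det|$. An irreducible generic representation of $G$ has the form
\begin{equation}\label{std}
\pi=\delta_1\nu^{s_1}\times\dots\times\delta_r\nu^{s_r},\qquad s_1\ge\dots\ge s_r,
\end{equation}
with $\delta_i$ a unitary discrete series of $\GL_{n_i}(F)$. We call $(n_1,\dots,n_r)$ its type. If every $n_i$ is even, the Jacquet-Langlands transfer $\pi_D$ is obtained by replacing each $\delta_i$ with its transfer $\delta_{i,D}$. Otherwise $\pi_D=0$. Let $\phi_\pi$ be the Langlands parameter of $\pi$. The representation $\wedge^3\phi_\pi\otimes\chi^{-1}$ is symplectic, so
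\[
\epsilon(\pi):=\epsilon(\tfrac12,\wedge^3\phi_\pi\otimes\chi^{-1},\psi)
\]
is a sign independent of $\psi$. The two local conjectures on this model are as follows (see \cite{J08,Wan16}, where the second is stated for $\chi=1$).

\begin{conj}\label{c1}
If $\pi$ is irreducible and generic, then $m(\pi)+m(\pi_D)=1$.
\end{conj}

\begin{conj}\label{c2}
If $\pi$ is irreducible and generic, then $m(\pi)=1$ if and only if $\epsilon(\pi)=1$.
\end{conj}

Wan \cite{Wan15,Wan16} proved Conjecture \ref{c1} for tempered $\pi$ by a local trace formula. He also proved Conjecture \ref{c2} for tempered $\pi$, except for the types $(6)$ and $(4,2)$ over $p$-adic fields. Wan and Zhang \cite{WZ} extended Conjecture \ref{c2} to a family of strongly tempered models. For the present model their theorem assumes the conjecture for a smaller model, and it excludes the $p$-adic discrete series. Non-tempered representations are studied in \cite{Wan17,Wan19,Wang}. We prove both conjectures in full.

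\begin{thm}\label{main}
Let $F$ be any local field of characteristic zero, $\chi$ any character of $F^\times$, and $\pi$ any irreducible generic representation of $\GL_6(F)$ with central character $\chi^2$. Then
\[
m(\pi)=\frac{1+\epsilon(\pi)}2,\qquad m(\pi_D)=\frac{1-\epsilon(\pi)}2 .
\]
\end{thm}

\begin{rmk}
The proof uses the stability theorem of the recent preprint \cite{DS} at one point. It is needed only for supercuspidal $\pi$ in residue characteristic $2$, and only to identify Shahidi's root number with the root number of the parameter.
\end{rmk}

\subsection{Organization of the paper and remarks on the proofs}
Section 2 fixes notation and states the known results on multiplicities that we use. Section 3 proves the archimedean case and reduces the $p$-adic case to tempered representations. It uses the orbit method and overlaps with \cite{Wan17,Wan19,Wang}.

The main new ingredient is in Section 4. For a supercuspidal representation $\pi$ of $\GL_{2k}(F)$ with $k\le3$, we restrict $\pi$ to $\GSp_{2k}$ and lift it to $\mathrm{GSO}(2,2)$. We show that the lift is $X(\pi)\boxtimes X(\pi)$, where $X(\pi)$ is a twisted Jacquet module. For $k=1$ this is Shimizu's lift \cite{Shi}. The shape of the result was suggested by Okada's factorization of a Pfaffian into two determinants \cite{Ok} and by the dualities in \cite{CD}; neither is used in the proof.

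Section 5 compares Shahidi's exterior cube $\gamma$-factor with that of the parameter. In Section 6 we use the theta lift to show that $m(\pi)$ records which half of a degenerate principal series of $\GSp_6$ supports the zeta integral of \cite{GR}. A global functional equation then shows that the root number records the same thing. This use of the degenerate principal series follows the work of Harris-Kudla, Prasad and Gan on trilinear forms \cite{HK,P07,Gan}, and Ginzburg and Rallis \cite[\S4]{GR} already pointed to the analogy. Section 7 treats representations of Steinberg type and completes the proof.

\section{Preliminaries}
\subsection{Notation and conventions}
Representations are smooth, and of Casselman-Wallach type if $F$ is archimedean. We write $\times$ and $\Ind$ for normalized induction, and $\ind$ for unnormalized compact induction. The central character of $\pi$ is $\omega_\pi$. We also write $\chi$ for $\chi\circ\det$ on $\GL_2(F)$ and for its analogue on $D^\times$. For $\sigma$ unitary supercuspidal, $\St_n(\sigma)$ is the generalized Steinberg representation, and $\Speh(\sigma)$ is the irreducible quotient of $\sigma\nu^{1/2}\times\sigma\nu^{-1/2}$.

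Twisting $\pi$ by $\nu^c$ and $\chi$ by $|\cdot|^{3c}$ changes neither side of Theorem \ref{main}. \textbf{We therefore assume that $\chi$ is unitary.} Then $\sum n_is_i=0$ in \eqref{std}, and $\pi_0=\delta_1\times\dots\times\delta_r$ is tempered with central character $\chi^2$.

Let $V=F^{2k}$ have basis $e_1,f_1,\dots,e_k,f_k$, and let $V_i$ be spanned by the first $i$ pairs. For basis vectors $x,y$, let $g_{xy}$ be the coefficient of $x$ in $gy$. Let $U$ be the unipotent radical of the stabilizer of the flag $(V_i)$, and put
\[
\xi(u)=\psi\Big(\sum_{i<k}u_{e_ie_{i+1}}+u_{f_if_{i+1}}\Big).
\]
The group $H_0=\GL_2(F)$ acts in the same way on each pair $(e_i,f_i)$. For $k=3$ this is the notation of Section 1. If $F$ is $p$-adic, $X(\pi)=\pi_{U,\xi}$ is an exact functor to representations of $H_0$, and $m(\pi)=\dim\Hom_{H_0}(X(\pi),\chi)$ for $k=3$. We define $X$ on $\GL_k(D)$ in the same way.

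\subsection{Known results}
\begin{enumerate}
\item[(A)] \cite{Nien,JLX,JSZ} If $\pi$ is irreducible, then $m(\pi)\le1$.
\item[(B)] \cite[Theorem 1.2 and \S5.6]{Wan16} Let $F$ be $p$-adic and $\pi$ tempered. Then $m(\pi)+m(\pi_D)=1$. For the type $(4,2)$, $m(\pi)=\dim\Hom_{H_0}(X(\delta_1)\otimes\delta_2,\chi)$. For the type $(2,2,2)$, $m(\pi)=\dim\Hom_{H_0}(\delta_1\otimes\delta_2\otimes\delta_3,\chi)$.
\item[(C)] \cite{P90,P07} Let $F\neq\BC$, and let $\delta_1,\delta_2,\delta_3$ be discrete series of $\GL_2(F)$ whose central characters have product $\chi^2$. The dimensions of $\Hom_{H_0}(\otimes\delta_i,\chi)$ and $\Hom_{D^\times}(\otimes\delta_{i,D},\chi)$ add up to $1$. The first is $1$ exactly when $\epsilon(\frac12,\otimes\phi_{\delta_i}\otimes\chi^{-1})=1$.
\item[(D)] \cite{GT,BW} Let $F$ be $p$-adic and $\delta$ a discrete series of $\GL_4(F)$ with central character $\mu^2$. Then $\Hom_{D^\times}(X(\delta_D),\mu)\ne0$ if and only if $\phi_\delta$ is symplectic with similitude character $\mu$.
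\item[(E)] \cite{CFGK} Let $F$ be $p$-adic and $\sigma$ a unitary supercuspidal representation of $\GL_k(F)$. Then $X(\Speh(\sigma))$ is the character $\omega_\sigma\circ\det$.
\end{enumerate}

\subsection{The epsilon factor}
We write $\epsilon(\rho)$ for $\epsilon(\frac12,\rho,\psi)$. The following computation is that of \cite[\S\S6.2, 8.3]{Wan16}, with the twist by $\chi$ included.

\begin{lem}\label{eps}
We have $\epsilon(\pi)=\epsilon(\pi_0)$, and this sign is $1$ if some $n_i$ is odd. For the types $(2,2,2)$ and $(4,2)$ it equals, respectively,
\[
\epsilon(\phi_{\delta_1}\otimes\phi_{\delta_2}\otimes\phi_{\delta_3}\otimes\chi^{-1})
\qquad\text{and}\qquad
\omega_{\delta_2}(-1)\,\epsilon(\wedge^2\phi_{\delta_1}\otimes\phi_{\delta_2}\otimes\chi^{-1}).
\]
\end{lem}

\begin{proof}
The sign $\epsilon(\pi)$ is continuous in $(s_i)$ on the hyperplane $\sum n_is_i=0$, so it is constant there. Recall that $\epsilon(\rho\oplus\rho^\vee)=\det\rho(-1)$. If some $n_i$ is odd, then $\phi_\pi=\phi\oplus\phi'$ with dimensions $(5,1)$ or $(3,3)$. In these cases $\wedge^3\phi_\pi\otimes\chi^{-1}=\rho\oplus\rho^\vee$, where $\rho\otimes\chi$ is $\wedge^3\phi$ or $\wedge^3\phi\oplus(\wedge^2\phi\otimes\phi')$. In both, $\det\rho(-1)=1$. For the two even types, the complement of the displayed summand is $\rho\oplus\rho^\vee$, with $\det\rho(-1)=\prod\omega_{\delta_i}(-1)=1$ and $\det\rho(-1)=\omega_{\delta_2}(-1)$ respectively.
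\end{proof}

\section{Reduction to the tempered case}
\subsection{An upper bound}
Let $Q$ be a standard parabolic subgroup and $\sigma$ a representation of its Levi factor. A point $x\in G/Q$ is a flag. Let $Q_x$ be its stabilizer, $N_x$ the unipotent radical of $Q_x$, and $H_x=H\cap Q_x$. For a member $E$ of the flag, let $E^{(i)}$ be the image of $E\cap V_i$ in $V_i/V_{i-1}=F^2$. These subspaces determine the $U$-orbit of $x$, so $H$ has finitely many orbits. By Bruhat's theory, $m(\Ind_Q^G\sigma)$ is at most the sum over these orbits, and over $j\ge0$, of the dimensions of
\begin{equation}\label{bruhat}
\Hom_{H_x}\big(\sigma\delta_Q^{1/2}\delta_{H_x}^{-1}\otimes\Sym^j(\mathfrak h^\perp\cap\mathfrak n_x),\theta\big).
\end{equation}
Only $j=0$ occurs if $F$ is $p$-adic.

The group $U\cap N_x$ acts unipotently on the source. So \eqref{bruhat} vanishes unless $\xi$ is trivial on this group, in which case we call $x$ relevant. The group induces all maps $V_{i+1}/V_i\to V_i/V_{i-1}$ that strictly lower the induced filtrations. Hence $x$ is relevant exactly when
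\begin{equation}\label{rel}
E^{(1)}\subset E^{(2)}\subset\dots\subset E^{(k)}\quad\text{for every member $E$ of the flag.}
\end{equation}
Over $D$ each $V_i/V_{i-1}$ is a line, and only the open $U$-orbit satisfies \eqref{rel}. For $p$-adic $F$ it follows that
\begin{equation}\label{multD}
X(\pi_1\times\pi_2)\cong X(\pi_1)\otimes X(\pi_2)\qquad\text{on }\GL_k(D).
\end{equation}
In particular $m(\pi_D)=m(\pi_{0,D})$ in the $p$-adic case.

\begin{lem}\label{upper}
Let $\pi$ be of type $(2,2,2)$, $(4,2)$ or $(2,4)$. Then only the open orbit contributes to \eqref{bruhat}. Thus $m(\pi)$ is at most the dimension of the corresponding space in {\rm(B)} or {\rm(C)} for $\pi_0$. The same holds for $\pi_D$.
\end{lem}

\begin{proof}
The open orbit gives the stated space, because $\sum n_is_i=0$. The case of $\pi_D$ was explained above. The table lists the non-open $H$-orbits satisfying \eqref{rel}; for the type $(2,2,2)$ compare \cite[\S2]{Wang}. Let $a=\diag(t,t^{-1})\in H_0$, which fixes each listed flag.
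\[
\begin{array}{c|c|c|c|c}
\text{flag}&\delta_Q(a)&\delta_{H_x}(a)&\text{Jacquet module}&(i,l)\\\hline
\langle e_2,e_3\rangle\subset\langle e_2,e_3,f_2,f_3\rangle&|t|^8&|t|^4&\delta_3,\ (1,1)&(1,2)\\
\langle e_3,f_3\rangle\subset\langle e_1,e_2,e_3,f_3\rangle&|t|^8&|t|^4&\delta_1,\ (1,1)&(2,3)\\
\langle e_2,e_3\rangle\subset\langle e_1,e_2,e_3,f_3\rangle&|t|^{16}&|t|^8&\delta_2,\ (1,1)&(1,3)\\
\langle e_1,e_2,e_3,f_3\rangle&|t|^{12}&|t|^8&\delta_1,\ (3,1)&(1,2)\\
\langle e_2,e_3\rangle&|t|^{12}&|t|^8&\delta_2,\ (1,3)&(1,2)
\end{array}
\]
The unipotent subgroup of $H_x$ on which $a$ has weight $2$ lies in $\ker\theta$. It acts trivially on all but one of the factors of $\sigma$. On the remaining factor it acts through the full unipotent radical shown in the fourth column. The $\delta$'s are tempered. Hence the eigenvalues of $a$ on the coinvariants of $\sigma\delta_Q^{1/2}\delta_{H_x}^{-1}$ have absolute value $|t|^{1+c+2(s_i-s_l)}$ with $c\ge0$.

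If $F=\BR$, only the first three rows occur. There $a$ has nonnegative weights on $\mathfrak h^\perp\cap\mathfrak n_x$, since $\mathfrak h^\perp\subset\mathfrak p$ and no map $e_{i'}\mapsto f_{l'}$ with $l'\le i'$ lies in $\mathfrak n_x$. Filtering $\Sym^j$ by lines, we see that it can only increase $c$. The exponent is therefore positive, while $\theta(a)=1$. So \eqref{bruhat} vanishes.
\end{proof}

\subsection{The $p$-adic case}
\begin{lem}\label{lower}
If $F$ is $p$-adic, then $m(\pi)\ge m(\pi_0)$ for every $\pi$ of the form \eqref{std}, irreducible or not.
\end{lem}

\begin{proof}
Let $\mathcal O$ be the coordinate ring of the connected torus of twists $\otimes\nu^{s_i}$ with $s_i\in\BC$ and $\sum n_is_i=0$. The universal induced representation $\pi_{\mathcal O}$ is admissible and finitely generated. We show that its module $\mathcal M$ of $(H,\theta)$-coinvariants is finitely generated over $\mathcal O$.

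By \cite[\S4.2]{Wan16}, $G=HA^+\mathcal K$ with $\mathcal K$ compact. Here $A^+$ is a chamber for a Borel subgroup $\bar B$ such that $H\bar B$ is open, and $b\mapsto a^{-1}ba$ is non-expanding on $\bar B$ for $a\in A^+$. So $\mathcal M$ is generated by the classes of $\pi_{\mathcal O}(a)v$, with $a\in A^+$ and $v$ in a finite set. All these vectors are fixed by one neighborhood $C$ of $1$ in $\bar B$. Choose a compact open subgroup $K_0\subset(\ker\theta)C$. Averaging $\pi_{\mathcal O}(a)v$ over $K_0$ does not change its class, so $\mathcal M$ is a quotient of $\pi_{\mathcal O}^{K_0}$.

The support of $\mathcal M$ is thus Zariski closed. If $m(\pi_0)=1$, it contains all unitary twists by (B), and these are Zariski dense.
\end{proof}

Lemmas \ref{upper} and \ref{lower} and (A) give $m(\pi)=m(\pi_0)$ for irreducible $\pi$. By \eqref{multD} and Lemma \ref{eps}, the $p$-adic case of Theorem \ref{main} is now reduced to tempered $\pi$.

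\subsection{The archimedean case}
The next lemma uses the open orbit method of \cite{GSS,Wan17}.

\begin{lem}\label{archlower}
Let $F$ be archimedean and $\tau$ an irreducible representation of $M$ with $\Hom_{H_0}(\tau,\chi)\neq0$. Then $m(\Ind_{\bar P}^G\tau)\ge1$. The same holds for $\GL_3(D)$.
\end{lem}

\begin{proof}
Let $p=p_2p_4/\det$, where $p_i$ is the leading $i\times i$ minor (or the corresponding reduced norm). This function is right $H$-invariant, it equals $\det m_1/\det m_3$ on $M$, and $\{p\ne0\}=\bar PU$. Write $\tau$ as a quotient of a minimal principal series of $M$, and take $0\ne\ell\in\Hom_{H_0}(\tau,\chi)$.

The formula $f\mapsto\int_U\ell(f(u))\xi(u)^{-1}du$ defines a nonzero tempered distribution $T$ on $\{p\neq0\}$. It is equivariant on the left under a minimal parabolic subgroup, with finite-dimensional coefficients, and on the right under $H$. These groups have finitely many double cosets after complexification, so $T$ is holonomic. By Bernstein's theorem \cite{Ber}, $|p|^sT$ extends to $G$ for $\mathrm{Re}\,s\gg0$ and continues meromorphically in $s$.

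We obtain a nonzero meromorphic family of $(H,\theta)$-equivariant forms on a minimal principal series of $G$. For large $\mathrm{Re}\,s$ it factors through $\Ind_{\bar P}^G(\tau\otimes|p|^{\pm s})$. In the compact picture this condition does not depend on $s$, so it holds for all $s$. The leading Laurent coefficient at $s=0$ is the required form.
\end{proof}

Let $F$ be archimedean. Suppose first that some $n_i=1$. Then $\pi\cong\Ind_{\bar P}^G(\tau_1\otimes\tau_2\otimes\tau_3)$, with all $\tau_i$ irreducible generic and $\tau_3$ a principal series. By Frobenius reciprocity, a trilinear form is a form on $\tau_1\otimes\tau_2$ that transforms by a certain character of the Borel subgroup. For a suitable character $\mu$, one is given by the leading coefficient at $s=0$ of the meromorphic Rankin-Selberg integral
\[
\int_{F^\times}W_1(\diag(a,1))W_2(\diag(-a,1))\mu(a)|a|^s\,d^\times a .
\]
So $m(\pi)=1$ by Lemma \ref{archlower} and (A). Also $\pi_D=0$ and $\epsilon(\pi)=1$.

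Otherwise $F=\BR$ and $\pi$ has type $(2,2,2)$. By Lemmas \ref{upper} and \ref{archlower}, $m(\pi)$ and $m(\pi_D)$ are the two dimensions in (C). With Lemma \ref{eps}, this proves Theorem \ref{main} for archimedean $F$.

\section{A theta lift}
In this section $F$ is $p$-adic, $k\le3$ and $G=\GL(V)$.

\subsection{The statement}
Let $\CA$ be the set of nondegenerate alternating forms on $V$, and let $\CS=\Cc(\CA\times V\times V)$. For $g\in G$ and $h\in\GL_2(F)$ put
\begin{gather*}
(g\Phi)(\Omega;x,y)=\Phi(g^*\Omega;g^{-1}x,g^{-1}y),\qquad (h\Phi)(\Omega;x,y)=\Phi(\det(h)^{-1}\Omega;(x,y)h),\\
(\CF\Phi)(\Omega;x,y)=\int_V\Phi(\Omega;x,y')\psi(\Omega(y,y'))\,dy',
\end{gather*}
where the measure is self-dual for $\psi\circ\Omega$. Then $\CF^2=1$, and $G$ commutes with $h$ and $\CF$. For fixed $\Omega$, the space $\Cc(V\times V)$ is the Weil representation of $\Sp(V)\times\mathrm O(2,2)$, and $\CF$ is a reflection in $\mathrm O(2,2)$. The operators $h\cdot\CF h'\CF$ give the usual action of $\mathrm{GSO}(2,2)=(\GL_2\times\GL_2)/F^\times$. Put
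\[
\Sigma(\pi)=(\pi\otimes\CS)_G=(\pi\otimes\Cc(V\times V))_{\Sp(V)}.
\]

\begin{thm}\label{theta}
If $\pi$ is irreducible and supercuspidal, then $\Sigma(\pi)\cong X(\pi)\boxtimes X(\pi)$ as representations of $\GL_2(F)\times\GL_2(F)$.
\end{thm}

We first compute $\Sigma(\pi)$ as a module over the first factor. We then show that $\CF$ interchanges the two tensor factors found. We use the localization principle and the theory of mirabolic subgroups of \cite{BZ} throughout.

\subsection{Kloosterman integrals}
\begin{lem}\label{chain}
Let $R$ be the unipotent radical of a parabolic subgroup with Lie algebra $\mathfrak q$, and let $r\mapsto\psi(\tr(E(r-1)))$ be a character of $R$. If it is trivial on the stabilizer of $\Omega\in\CA$, then there is $Y\in E+\mathfrak q$ all of whose cyclic subspaces are isotropic for $\Omega$.
\end{lem}

\begin{proof}
For the trace form, $E\in(\mathfrak r\cap\mathfrak{sp}(\Omega))^\perp=\mathfrak q+\mathfrak{sp}(\Omega)^\perp$. So some $Y\in E+\mathfrak q$ is self-adjoint. Then $\Omega(Y^ix,Y^jx)=\Omega(x,Y^{i+j}x)=\Omega(Y^{i+j}x,x)$, which forces this number to be $0$.
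\end{proof}

Let $(b_1,\dots,b_{2k})=(e_1,\dots,e_k,f_k,\dots,f_1)$. Let $N$ be the upper unipotent group in this basis, with character $\psi_N(n)=\psi(\sum n_{i,i+1})$, and let $W_v$ be the Whittaker function of $v\in\pi$. Let $P_1$ be the stabilizer of $e_1$, and $P_2$ the stabilizer of both $e_1$ and $f_1$. Since $\pi$ is supercuspidal, $v\mapsto W_v|_{P_1}$ identifies $\pi$ with $\ind_N^{P_1}\psi_N$. For $t,a\in T=(F^\times)^k$ put
\[
d_t=\diag(1,\dots,1,t_1,\dots,t_k)\ \text{ in the basis }(b_i),\qquad\Omega_a=\sum a_i\,e_i^*\wedge f_i^* .
\]
With $U^+=U\cap N$, define linear forms on $X(\pi)$ and on $\CY=\Cc(\CA)_{U,\xi^{-1}}$ by
\[
\kappa_t(v)=\int_{U^+\bs U}W_v(d_tu)\xi(u)^{-1}du,\qquad o_a(\varphi)=\int_U\varphi(u^*\Omega_a)\xi(u)\,du.
\]
Unipotent orbits are closed, so both integrands are compactly supported.

\begin{lem}\label{density}
The spaces $X(\pi)$ and $\CY$ are nonzero, and the $\kappa_t$ and the $o_a$ separate their points. The action $(h\star\varphi)(\Omega)=\varphi(\det(h)^{-1}h^*\Omega)$ of $H_0$ on $\CY$ is trivial.
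\end{lem}

\begin{proof}
In the basis $e_1,\dots,e_k,f_1,\dots,f_k$, the group $U$ consists of the matrices $\left(\begin{smallmatrix}n_1&b\\c&n_2\end{smallmatrix}\right)$ with $n_1,n_2$ in the upper unipotent group $N_k$ and $b,c$ strictly upper triangular. Let $C\subset U$ be the subgroup with $n_i=1$ and $b=0$. Let $U^\sharp$ consist of the matrices with $n_i\in N_k$, $c=0$ and the last row of $b$ zero, and give it the character defined by the same formula as $\xi$.

For any smooth representation, integration over $C$ identifies the $(U,\xi)$-coinvariants with the $(U^\sharp,\xi)$-coinvariants, and likewise for $\xi^{-1}$. This is root exchange \cite[Lemma 2.2]{GRS}. For $k=3$, one exchanges $c_{12},c_{23}$ with $b_{11},b_{22}$, and then $c_{13}$ with $b_{21}$. Write $U^\sharp=R\rtimes N_k$, where $R=\{n_2=1\}$.

For $\pi$, the $R$-coinvariants are given by restricting $W_v$ to the general linear group of $\langle f_i\rangle$, and they form its Gelfand-Graev representation. For $\Cc(\CA)$, Lemma \ref{chain} shows that only forms for which $\langle e_1,\dots,e_k\rangle$ is isotropic contribute. Such a form is given by the invertible matrix $(\Omega(e_i,f_j))$ and the alternating matrix $(\Omega(f_i,f_j))$, and the $b$'s act transitively on the latter.

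So in both cases we obtain the coinvariants of $\Cc(\GL_k(F))$ under two opposite maximal unipotent subgroups, acting on the two sides with generic characters. Up to nonzero factors, $\kappa_t$ and $o_a$ become the orbital integrals at diagonal matrices. By Jacquet's density theorem \cite{Jac}, these integrals separate the points of this space. Finally, $h^*\Omega_a=\det(h)\Omega_a$ gives $o_a(h\star\varphi)=o_a(\varphi)$.
\end{proof}

\subsection{The action of the first factor}
Let $\CS''\subset\CS'\subset\CS$ be the subspaces of functions supported where $x\wedge y\neq0$ and where $x\neq0$. Put $N'=N\cap P_2$ and $\psi_t(n)=\psi_N(d_tnd_t^{-1})$. For $\Phi\in\CS''$, write $o_a(\Phi)$ for $o_a(\Phi(\cdot\,;e_1,f_1))$, and set
\begin{equation}\label{L}
L_{t,a}(v\otimes\Phi)=\int_{U^+\bs G}W_v(d_tg)\,o_a(g\Phi)\,dg .
\end{equation}

\begin{lem}\label{cpt}
The integrand in \eqref{L} is compactly supported.
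\end{lem}

\begin{proof}
The factor $o_a(g\Phi)$ has compact support modulo $P_2$. On each coset of $P_2$, the factor $W_v(d_tg)$ has compact support modulo $N'$. It remains to show that $n\mapsto o_a(n\varphi)$ has compact support on $U^+\bs N'$.

For $k=3$, representatives for this quotient are the products $j(x_2,x_3)m(\mu,\lambda)$, where
\[
j(x_2,x_3):f_2\mapsto f_2+x_2e_2,\ f_3\mapsto f_3+x_3e_3,\qquad m(\mu,\lambda):f_2\mapsto f_2+\mu e_3+\lambda f_3,
\]
and the other basis vectors are fixed. For $u\in U$ put $\alpha=u_{f_1e_2}$ and $\beta=u_{f_2e_3}$. The element $j=j(x_2,x_3)$ fixes $\Omega_a$ and normalizes $U$, with
\[
\xi(j^{-1}uj)=\xi(u)\psi((\alpha-\beta)x_2+\beta x_3).
\]
Therefore
\begin{equation}\label{four}
o_a(j\varphi)=\int_U\varphi(u^*\Omega_a)\xi(u)\psi(-(\alpha-\beta)x_2-\beta x_3)\,du.
\end{equation}
The vector $\varphi$ is fixed by a neighborhood of $1$ in the normal subgroup $\Hom(V/V_1,V_1)$ of $P_2$. So $o_a(n\varphi)\neq0$ forces $n^{-1}f_2$ to be bounded modulo $V_1$, which bounds $x_2,\mu,\lambda$. Then \eqref{four} bounds $x_3$. For $k=2$ only $x_2$ occurs, and for $k=1$ the quotient is a point.
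\end{proof}

\begin{prop}\label{first}
We have $\Sigma(\pi)=(\pi\otimes\CS')_G=(\pi\otimes\CS'')_G$. There is an isomorphism $\Sigma(\pi)\cong X(\pi)\otimes\CY$ under which the first $\GL_2(F)$ acts through $X(\pi)$ alone, and $L_{t,a}=\kappa_t\otimes o_a$.
\end{prop}

\begin{proof}
The restriction of $\pi$ to $\Sp(V)$ is projective, so $(\pi\otimes\cdot)_{\Sp(V)}$ is exact. The stabilizer of a dependent pair $(x,y)$ contains a conjugate of $P_1$. Moreover $(\pi\otimes\Cc(\CA))_{P_1}\cong\Cc(\CA)_{N,\psi_N^{-1}}$, even after a twist by a power of $\nu$. This space is zero by Lemma \ref{chain}, because the operators $Y$ in question have a cyclic vector. The first assertion follows.

Let $U_i$ be the unipotent radical of the stabilizer of $V_1\subset\dots\subset V_i$. Expand $\pi|_{P_2}$ successively along the abelian groups $U_i/U_{i-1}$, for $1\le i<k$. Their characters correspond to pairs of vectors in $V/V_i$, and the independent pairs form one open orbit. Taking that orbit at each step gives a submodule $\pi^\circ\cong\ind_U^{P_2}X(\pi)$ of $\pi$. The quotient $\pi/\pi^\circ$ is filtered by pieces attached to dependent pairs.

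We claim that $(\pi/\pi^\circ)\otimes\Cc(\CA)$ has no $P_2$-eigenfunctional. By localization we may fix $i$ and a dependent pair, with corresponding character $\eta$ of $U_i$. If the pair is zero, then $\pi_{U_i,\eta}=0$ by cuspidality. Otherwise, after conjugating by $H_0$, the pair is $(0,z)$, and its stabilizer is the mirabolic subgroup of $\GL(V/V_i)$ fixing $z$. By cuspidality, $\pi_{U_i,\eta}$ is a multiple of the Gelfand-Graev representation of this mirabolic subgroup.

An eigenfunctional would thus give nonzero twisted coinvariants of $\Cc(\CA)$ for a group $R$ as in Lemma \ref{chain}. Here $E$ sends $f_1\mapsto\dots\mapsto f_i\mapsto z$ and then runs through a full flag of $V/V_i$. For every $Y\in E+\mathfrak q$, the cyclic subspace of $f_1$ has dimension at least $2k-i>k$, so it is not isotropic. This proves the claim.

Now $\pi\otimes\CS''=\ind_{P_2}^G(\pi\otimes\Cc(\CA))$ has the submodule
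\[
\ind_{P_2}^G(\pi^\circ\otimes\Cc(\CA))=\ind_U^G(X(\pi)\otimes\Cc(\CA)).
\]
Integration over $U\bs G$ identifies its $G$-coinvariants with $X(\pi)\otimes\CY$. Substituting $g\to hg$ in this integral shows that $h\in\GL_2(F)$ acts as $h\otimes(h\star)$, which is $h\otimes1$ by Lemma \ref{density}. By the claim, $X(\pi)\otimes\CY\to\Sigma(\pi)$ is onto. Integrating first over $U^+\bs U$ in \eqref{L} shows that $L_{t,a}$ pulls back to $\kappa_t\otimes o_a$. By Lemma \ref{density} the map is therefore injective.
\end{proof}

\subsection{Comparison of orbital integrals}
For $t,a\in T$ consider the point
\[
z(t,a)=\Big(\sum_i\frac{a_i}{t_i}\,b_{2i-1}^*\wedge b_{2i}^*;\ b_1,\ \sum_it_ib_{2i}\Big)\in\CA\times V\times V.
\]
The stabilizer of its first coordinate in $N$ is the group of substitutions $b_{2i}\mapsto b_{2i}+x_ib_{2i-1}$. So $N$ acts freely on the orbit of $z(t,a)$. For $\Phi\in\CS'$ the integral
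\[
O_{t,a}(v\otimes\Phi)=\int_GW_v(g)\,(g\Phi)(z(t,a))\,dg
\]
has a compactly supported integrand, and it defines a linear form on $\Sigma(\pi)$. We write $\doteq$ for equality up to a positive constant times a product of real powers of the $|t_i|$ and $|a_i|$.

\begin{prop}\label{match}
We have $L_{t,a}\doteq O_{t,a}$.
\end{prop}

\begin{proof}
Integrate first over $U^+\bs N'$ in \eqref{L}. This gives $\int_{N'\bs G}W_v(d_tg)\mathcal D((g\Phi)(\cdot\,;e_1,f_1))\,dg$, where
\[
\mathcal D(\varphi)=\int_{U^+\bs N'}\psi_t(n)\int_U\varphi((un)^*\Omega_a)\xi(u)\,du\,dn .
\]
We show that $\mathcal D$ is a single $N'$-orbital integral. Let $k=3$ and $\tau=1/t_1$, so that on $N'$
\[
\psi_t(n)=\psi(n_{12}+n_{23}+\tau n_{34}+(t_1/t_2)n_{45}).
\]

\emph{Step 1.} Write $n=j(x_2,x_3)m$, with $\psi_t(j)=\psi(\tau x_3)$. By \eqref{four} and Fourier inversion, the integral over $x_2,x_3$ restricts the integral over $U$ to the locus $\alpha=\beta=\tau$.

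Conjugation by $j$ shifts $u_{f_1f_2}$ and $u_{f_2f_3}$ by $\tau x_2$ and $\tau x_3$. So each point of this locus is uniquely $j^{-1}u(\gamma,r)u^+j$, where $u^+\in U^+$ and
\[
u(\gamma,r):\ e_2\mapsto e_2+\tau f_1,\quad e_3\mapsto e_3+\tau f_2+\gamma f_1,\quad f_3\mapsto f_3+rf_1 .
\]
The value of $\xi$ at this point is $\psi_t(u^+j)$, and $j^{-1}$ fixes $\Omega_a$. Let $N''=\{n\in N':n_{45}=0\}$, a normal subgroup of $N'$. We obtain
\begin{equation}\label{step1}
\mathcal D(\varphi)\doteq\int_F\psi(\lambda t_1/t_2)\Big(\int_{F^2}\int_{N''}\varphi\big((u(\gamma,r)m(0,\lambda)n)^*\Omega_a\big)\psi_t(n)\,dn\,d\gamma\,dr\Big)d\lambda .
\end{equation}
Step 2 will show that the integrand in parentheses has compact support, which justifies this rearrangement.

\emph{Step 2.} The form $(u(\gamma,r)m(0,\lambda))^*\Omega_a$ is the Gram matrix of $\Omega_a$ in the frame
\[
w_1=e_1,\quad w_2=e_2+\tau f_1,\quad w_3=e_3+\tau f_2+\gamma f_1,\quad w_4=f_3+rf_1,\quad w_5=f_2+\lambda w_4,\quad w_6=f_1.
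\]
Project orthogonally away from $\langle w_1,w_2\rangle$. Modulo $e_1$, this replaces $f_1$ by $-e_2/\tau$, so $w_3,w_4,w_5$ become
\[
w_3'\equiv e_3+\tau f_2-(\gamma/\tau)e_2,\qquad w_4'\equiv f_3-(r/\tau)e_2,\qquad w_5'\equiv f_2+\lambda w_4'.
\]
The frame $(w_1,w_2,w_3',w_4',w_5'-w_3'/\tau,w_6)$ differs from $(w_i)$ by an element of $N''$ whose only nonzero superdiagonal entry is $n_{23}=-\gamma/\tau$. Its Gram matrix $\Gamma=\Gamma(\Delta,\eta)$ has the following entries above the diagonal, all others being zero:
\begin{gather*}
\Gamma_{12}=a_1\tau,\qquad\Gamma_{16}=a_1,\qquad\Gamma_{36}=a_2,\qquad\Gamma_{45}=a_3/\tau,\\
\Gamma_{34}=\Delta:=a_3+a_2r,\qquad\Gamma_{35}=\eta:=\lambda\Delta-a_2\gamma/\tau .
\end{gather*}
The map $(\Delta,\eta,n)\mapsto n^*\Gamma(\Delta,\eta)$ from $F^2\times N''$ to $\CA$ is a closed embedding. Indeed, its inverse on the image is given by the same normalization, which divides only by $a_1\tau$ and $a_2$. Thus
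\[
\Psi(\Delta,\eta)=\int_{N''}\varphi(n^*\Gamma(\Delta,\eta))\psi_t(n)\,dn
\]
lies in $\Cc(F^2)$. The innermost integral in \eqref{step1} equals $\psi(-\gamma/\tau)\Psi(\Delta,\eta)$, and $-\gamma/\tau=(\eta-\lambda\Delta)/a_2$. Change variables from $(\gamma,r)$ to $(\Delta,\eta)$ and apply Fourier inversion in $\lambda$. With $\Delta_0=a_2t_1/t_2$, this gives
\[
\mathcal D(\varphi)\doteq\int_F\psi(\eta/a_2)\Psi(\Delta_0,\eta)\,d\eta\doteq\int_{N'}\varphi(n^*\Gamma(\Delta_0,0))\psi_t(n)\,dn.
\]
The last step uses $\Gamma(\Delta_0,\lambda\Delta_0)=m(0,\lambda)^*\Gamma(\Delta_0,0)$.

\emph{Step 3.} Substituting $g\to d_t^{-1}g$, we get $L_{t,a}\doteq\int_GW_v(g)(g\Phi)(\Omega;b_1,y)\,dg$. Here $y=t_3b_6$, and the nonzero pairings among $b_1,\dots,b_5,y$ are
\[
\Omega(b_1,b_2)=\frac{a_1}{t_1},\quad\Omega(b_3,b_4)=\frac{a_2}{t_2},\quad\Omega(b_4,b_5)=\frac{a_3}{t_2},\quad\Omega(b_1,y)=a_1,\quad\Omega(b_3,y)=a_2 .
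\]
Replace $b_5$ by $b_5+(a_3/a_2)b_3$, and $b_6$ by $b_6-(t_1b_2+t_2b_4)/t_3$. This change of basis lies in $\ker\psi_N$ and turns $(\Omega;b_1,y)$ into $z(t,a)$. The case $k=3$ follows.

For $k=2$, Step 1 alone applies, with $\psi_t(j)=\psi(\tau x_2)$. It gives the orbital integral of the Gram matrix of $(e_1,e_2+\tau f_1,f_2,f_1)$. In Step 3 we then have $y=t_2b_4$, and the nonzero pairings are $\Omega(b_1,b_2)=a_1/t_1$, $\Omega(b_2,b_3)=a_2/t_1$ and $\Omega(b_1,y)=a_1$. Replacing $b_3$ by $b_3+(a_2/a_1)b_1$ and $b_4$ by $b_4-t_1b_2/t_2$ gives $z(t,a)$. For $k=1$, the substitution $g\to d_t^{-1}g$ suffices.
\end{proof}

\subsection{Proof of Theorem \ref{theta}}
The operator $\CF$ preserves $\CS'$. In the integral defining $O_{t,a}$, integrate first over the stabilizer in $N$ of the form $\Omega=\sum c_i\,b_{2i-1}^*\wedge b_{2i}^*$, where $c_i=a_i/t_i$. Up to $\doteq$, this applies to the variable $y$ the functional
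\[
\varphi\longmapsto\int_{F^k}\varphi\Big(\sum u_ib_{2i-1}+t_ib_{2i}\Big)\psi\Big(-\sum u_i/t_i\Big)du .
\]
In these coordinates $\Omega(y,y')=\sum c_i(u_it_i'-t_iu_i')$. By Fourier inversion, $\CF$ turns this functional into the same one with $t_i$ replaced by $1/(c_it_i)=1/a_i$. Hence $O_{t,a}\circ\CF\doteq O_{1/a,1/t}$.

By Propositions \ref{first} and \ref{match}, there are nowhere vanishing functions $\mu_1,\mu_2$ on $T$ such that, for $x\in X(\pi)$ and $y\in\CY$,
\[
(\kappa_t\otimes o_a)(\CF(x\otimes y))=\mu_1(t)o_{1/t}(y)\cdot\mu_2(a)\kappa_{1/a}(x).
\]
By Lemma \ref{density}, it follows that $\CF(x\otimes y)=\iota(y)\otimes\iota'(x)$ for linear maps $\iota:\CY\to X(\pi)$ and $\iota':X(\pi)\to\CY$. Since $\CF^2=1$, the map $\iota$ is bijective and $\iota'=\pm\iota^{-1}$. So $\CF h\CF$ acts by $1\otimes\iota^{-1}h\iota$, and $1\otimes\iota$ is the required isomorphism. \qed

\section{The exterior cube gamma factor}
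Let $\gamma^{Sh}(s,\pi,\wedge^3\otimes\chi^{-1},\psi)$ be the factor of \cite{Sha} attached to the Levi subgroup of type $A_5$ in $E_6$. These factors are multiplicative and satisfy the global functional equation. They agree with the factors of the parameter at archimedean places and for generic constituents of principal series.

Let $F$ be $p$-adic. We call $\pi$ \emph{basic} if it is unitary supercuspidal, or if $\pi=\delta_1\times\delta_2$ has type $(4,2)$ with both $\delta_i$ unitary supercuspidal.

\begin{prop}\label{gamma}
If $\pi$ is basic, then $\gamma^{Sh}(s,\pi,\wedge^3\otimes\chi^{-1},\psi)=\gamma(s,\wedge^3\phi_\pi\otimes\chi^{-1},\psi)$.
\end{prop}

\begin{proof}
For the type $(4,2)$, multiplicativity reduces this to standard factors of $\GL_4$ and to the $\wedge^2\otimes\mathrm{std}$ factor of $\GL_4\times\GL_2$. The latter agrees with the factor of the parameter by \cite{Kim,Hen}. For supercuspidal $\pi$ we compare two global functional equations, in the manner of \cite{Del}.

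Suppose that $p$ is odd. The parameter $\phi_\pi$ is induced from a representation of $p$-power dimension of the Weil group of a tame extension \cite[\S1]{BH}. This extension has even degree, so it contains a quadratic extension $E/F$. Thus $\pi$ is automorphically induced from a supercuspidal representation of $\GL_3(E)$.

Globalize $E/F$ to $\mathbf E/K$, and globalize this representation to a cuspidal representation $\tau$ unramified at all other finite places \cite[Proposition 5.1]{Sha}. Let $\Pi$ be its automorphic induction \cite{AC}, and let $\bchi$ globalize $\chi$. If $c$ is the conjugation of $\mathbf E/K$, then
\[
L^S(s,\Pi,\wedge^3\otimes\bchi^{-1})=L^S(s,\omega_\tau\bchi_{\mathbf E}^{-1})\,L^S(s,\tau\times(\tau^c)^\vee\otimes\omega_\tau^c\bchi_{\mathbf E}^{-1}).
\]
The right side has a functional equation with the local factors of the parameters. At every other finite place $\Pi_v$ is a constituent of a principal series. Comparing with Shahidi's functional equation gives the result.

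Now let $p$ be arbitrary. An unramified twist only shifts $s$, so we may assume that $\chi$ has finite order, and we may twist $\pi$ by an unramified character. Choose a CM field $K$, with $K^+\neq\mathbb Q$, and a place $w$ split over $K^+$ such that $K_w=F$.

Poincar\'e series on a definite unitary group, followed by base change \cite{Lab}, give a regular algebraic conjugate self-dual cuspidal representation $\Pi$ of $\GL_6(\BA_K)$ with $\Pi_w$ an unramified twist of $\pi$. Its weight can be prescribed. We choose it so that the twenty sums of three distinct Hodge-Tate weights are distinct at each embedding. The compatible system $r$ of $\Pi$ is pure, totally odd polarizable, and compatible with the local Langlands correspondence \cite{CH,Car}. So every twist of $\wedge^3r$ by a character of finite order is pure, regular and totally odd polarizable. By \cite[Corollary 2.2]{PT}, the $L$-function of such a system is meromorphic and has a functional equation whose finite local factors are those of its Weil-Deligne representations.

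Let $S_0$ be the set of finite places other than $w$ at which $\Pi$ ramifies. Choose Hecke characters $\bchi,\mu$ of finite order with $\bchi_w=\chi$ and $\mu_w=1$, and with $\bchi_v=1$ and $\mu_v^3$ highly ramified for $v\in S_0$. Compare the two functional equations of $L^S(s,\Pi\otimes\mu,\wedge^3\otimes\bchi^{-1})$.

By \cite[Theorem 1.1]{DS}, two generic representations of $\GL_6(K_v)$ with the same central character have the same factor $\gamma^{Sh}(s,\cdot,\wedge^3,\psi)$ after a sufficiently ramified twist. The same holds for the factors of the parameters \cite{Del}. So at $v\in S_0$ we may replace $\Pi_v$ by a principal series, and the two factors agree. They also agree at the finite places outside $S_0\cup\{w\}$.

The ratio of the two factors at $w$ is therefore a ratio of archimedean factors, which does not depend on $\bchi$ and $\mu$. Repeating the argument with $w$ added to $S_0$ shows that this ratio is $1$.
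\end{proof}

\section{The Ginzburg-Rallis integral}
\subsection{The degenerate principal series}
Let $G'=\GSp_6(F)\subset G$ be defined by the antidiagonal form $\Omega$ with entries $(1,1,1,-1,-1,-1)$, and let $\simi$ be its similitude character. Let $P'$ be the Siegel parabolic subgroup, with upper left block $A$. Put $I(s)=\Ind_{P'}^{G'}(|\det A|^s|\simi|^{-3s/2})$. Let $M^*(s):I(s)\to I(-s)$ be the intertwining operator normalized to preserve spherical vectors. It is holomorphic at $s=0$. We use the following facts.

If $F=\BC$, then $I(0)$ is irreducible \cite{LZ}, so $M^*(0)=1$. If $F$ is $p$-adic, then $I(0)=R^+\oplus R^-$, where $R^+$ and $R^-$ are the theta lifts of the trivial representations of $\mathrm O(2,2)$ and of the orthogonal group of $D$. The operator $M^*(0)$ acts on $R^\pm$ by $\pm1$ \cite{KR,Gan}. Moreover, $R^+$ is the space of $\mathrm O(2,2)$-coinvariants of the Weil representation, and the determinant character of $\mathrm O(2,2)$ does not occur in the correspondence with $\Sp_6$ \cite{Ra}.

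\begin{prop}\label{Rplus}
Let $F$ be $p$-adic and $\pi$ basic.
\begin{enumerate}
\item $\dim\Hom_{G'}(\pi\otimes I(0),\chi\circ\simi)\le1$.
\item $\Hom_{G'}(\pi\otimes R^+,\chi\circ\simi)\neq0$ if and only if $m(\pi)=1$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We follow the unfolding in \cite{GR} locally. The space consists of the forms on $\pi$ that transform by a certain character of $P'$. The Jacquet modules of $\pi$ of types $(3,3)$ and $(1,5)$ vanish. Write $x_{ij}$ for matrix entries.

Consider the characters of the unipotent radical of type $(3,3)$ that are trivial on its intersection with $G'$. The trivial one does not occur in $\pi$. The others form the $P'$-orbit of $\psi(x_{24}-x_{35})$. So we may pass to this twisted Jacquet module and to the stabilizer of the character.

Next expand along $x_{12},x_{13},x_{46},x_{56}$. The stabilizer contains the subgroup $x_{12}+x_{56}=x_{13}+x_{46}=0$. The trivial character gives a quotient of the Jacquet module of type $(1,5)$, and the other characters form the orbit of $\psi(x_{12}+x_{56})$. We arrive at eigenfunctionals of $T_1=\{\diag(a,a,b,a,b,b)\}$ on $\pi_{R,\psi_R}$. Here $R$ is the upper unipotent group with $x_{23}+x_{45}=0$. The character $\psi_R$ is trivial on $R\cap G'$ and equals $\psi(x_{12}+x_{24}-x_{35}+x_{56})$ where $x_{23}=0$.

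Root exchange replaces $R$ by the upper unipotent group with $x_{34}=0$. Finally expand along $x_{43}$. The trivial character gives a quotient of a Jacquet module of type $(3,3)$. Each other character gives the one-dimensional Whittaker quotient, and $T_1$ modulo the center permutes these characters simply transitively. This proves (1).

(2) Let $\Lambda$ be the Lagrangian fixed by $P'$. The functional
\[
\Phi\longmapsto\int_{F^\times}\int_{\Lambda\times\Lambda}\Phi(c\Omega;x,y)\chi(c)|c|^3\,dx\,dy\,d^\times c
\]
is $\CF$-invariant. It transforms by $\chi$ under $\GL_2(F)$, and by $\delta_{P'}^{1/2}(\chi\circ\simi)^{-1}$ under $P'$. By the facts recalled above, it identifies the $\chi\boxtimes\chi$-coinvariants of $\Cc(F^\times\Omega\times V\times V)$ with $R^+\otimes(\chi\circ\simi)^{-1}$. Hence
\[
\Hom_{G'}(\pi\otimes R^+,\chi\circ\simi)=\Hom_{\GL_2\times\GL_2}(\Sigma(\pi),\chi\boxtimes\chi).
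\]
For supercuspidal $\pi$ this space has dimension $m(\pi)^2$, by Theorem \ref{theta}.

Now let $\pi$ be induced from the stabilizer of a plane $E$, with $\delta_2$ on $\GL(E)$ and $\delta_1$ on $\GL(V/E)$. The group $G'$ has two orbits on planes. We claim that the isotropic orbit contributes nothing to the $G'$-homology of $\pi\otimes I(0)\otimes(\chi\circ\simi)^{-1}$, in any degree.

To see this, filter $I(0)$ by the orbits of the stabilizer of $E$ on Lagrangians $\Lambda'$. Choose $w\in\Lambda'\cap E^\perp$ outside $E$. The unipotent radical of the stabilizer of $(E,\Lambda')$ contains the maps
\[
z\mapsto z+\Omega(z,w)y+\Omega(z,y)w,\qquad y\in E+Fw .
\]
These act trivially on $E$. On $V/E$ they act through the full unipotent radical of the stabilizer of $Fw$. Since $\delta_1$ is supercuspidal, the claim follows.

The same then holds for the direct summand $R^+$, so only the nondegenerate planes contribute. The Weil representation for $E^\perp\oplus E$ is the tensor product of those for $E^\perp$ and $E$. Therefore our space is
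\[
\Hom_{\GL_2\times\GL_2}(\Sigma(\delta_1)\otimes\Sigma(\delta_2),\chi\boxtimes\chi).
\]
By Theorem \ref{theta} for $k=2$ and $k=1$, and by (B), it has dimension $m(\pi)^2$.
\end{proof}

\subsection{The zeta integral}
Let $w=\diag(1_2,\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right),1_2)$, and let $x(r)$ be the elementary matrix with $x_{34}=r$. Let $Z'$ be the center of $G'$ and $N_{G'}$ its upper unipotent subgroup. For a Whittaker function $W$ of $\pi$ and a section $f_s\in I(s)$, put
\[
Z(s,W,f)=\int_{Z'N_{G'}\bs G'}\int_FW(wx(r)g)f_s(g)\chi(\simi\,g)^{-1}\,dr\,dg .
\]
We use the following results of \cite{GR}; see \cite{Zh} for this normalization of $s$. Let $\Pi$ be a cuspidal representation of $\GL_6(\BA_K)$ with central character $\bchi^2$. The integral over $\GSp_6$, modulo the center, of a cusp form in $\Pi$ against the Siegel Eisenstein series and $(\bchi\circ\simi)^{-1}$ equals $\prod_vZ(s,W_v,f_v)$ for factorizable data. For unramified data the local factor is
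\[
\frac{L(\frac{1+s}2,\Pi_v,\wedge^3\otimes\bchi_v^{-1})}{\zeta_v(s+2)\zeta_v(2s+2)} .
\]
Changing $\psi_v$ only multiplies this by an exponential in $s$. At any place and any point $s$, the local integral is nonzero for some choice of data.

\begin{lem}\label{conv}
If $\pi$ is tempered, then $Z(s,W,f)$ converges absolutely for $\mathrm{Re}\,s>-1$.
\end{lem}

\begin{proof}
Use the Iwasawa decomposition, with $t=\diag(t_1,t_2,t_3,t_0/t_3,t_0/t_2,t_0/t_1)$, and substitute $r\to t_3^2r/t_0$. Put $\rho=\max(1,|r|)$. Then $W$ is evaluated at a torus element whose simple roots have absolute values $(a,b,c,b,a)$, where
\[
a=|t_1/t_2|,\qquad b=|t_2t_3/t_0|\rho,\qquad c=|t_0/t_3^2|\rho^{-2}.
\]
A tempered Whittaker function is bounded by the square root of the modulus character, times logarithmic factors, times a function that decreases rapidly for large $a,b,c$. Apart from the last two factors, the integrand is bounded by
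\[
(ab^2c^{1/2})^{1+\mathrm{Re}\,s}\rho^{-2-\mathrm{Re}\,s},
\]
with respect to the measure $d^\times a\,d^\times b\,d^\times c\,dr$. The lemma follows.
\end{proof}

For basic $\pi$, the form $Z(0,\cdot,\cdot)$ is thus a nonzero element of $\Hom_{G'}(\pi\otimes I(0),\chi\circ\simi)$. By Proposition \ref{Rplus}(1), it is nonzero on exactly one summand $R^{e(\pi)}$. By both parts of that proposition,
\begin{equation}\label{e}
m(\pi)=1\iff e(\pi)=+1 .
\end{equation}

\subsection{The global argument}
\begin{thm}\label{basic}
If $\pi$ is basic, then $m(\pi)=1$ if and only if $\epsilon(\pi)=1$.
\end{thm}

\begin{proof}
Choose a totally imaginary field $K$ with $K_{v_0}=F$. Choose a unitary Hecke character $\bchi$ with $\bchi_{v_0}=\chi$ that is unramified at the other finite places. If $\pi$ is supercuspidal, put $S_f=\{v_0\}$. Otherwise put $S_f=\{v_0,v_1\}$ for an auxiliary finite place $v_1$. We construct a cuspidal representation $\Pi$ with central character $\bchi^2$ such that:
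\begin{itemize}
\item $\Pi$ is unramified at the finite places outside $S_f$, and tempered at the complex places;
\item if $\pi$ is supercuspidal, then $\Pi_{v_0}=\pi$;
\item otherwise $\Pi_{v_1}$ is supercuspidal and $\Pi_{v_0}=\delta_1\nu^s\times\delta_2\nu^{-2s}$ with $s\in i\BR$.
\end{itemize}

We use the Poincar\'e series of a function $\otimes f_v$ with central character $\bchi^2$, compactly supported modulo the center, with $f_v(1)\ne0$ for all $v$. At the supercuspidal place take a matrix coefficient. In the second case, take $f_{v_0}$ in the component of $\pi$ in the Bernstein decomposition with fixed central character. A unitary representation in that component has the stated form. At the other finite places take the unit function.

At the complex places we use a differential operator to remove the non-tempered spectrum, in the spirit of \cite{LV}. A generic representation of $\GL_6(\BC)$ is induced from characters $z^{\lambda_i}\bar z^{\mu_i}$. If it is unitary and not tempered, then two of these characters differ by a real power of $|z|$. So it is killed by the central element $\mathbf z$ of the enveloping algebra that corresponds to the nonzero invariant polynomial
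\[
\prod_{i\neq j,\ i'\ne j'}(\lambda_i-\lambda_j-\mu_{i'}+\mu_{j'}).
\]
Take $f_v=\mathbf zf_v'$, with $f_v(1)\neq0$ and with $f_v'$ of very small support modulo the center. At the identity the Poincar\'e series then has a single nonzero term. It is a nonzero cusp form, and any $\Pi$ onto which it has a nonzero projection has the required properties.

Let $S=S_f\cup\{v\mid\infty\}$ and $L^S(s)=L^S(s,\Pi,\wedge^3\otimes\bchi^{-1})$. For $v\in S$ choose data with $Z(0,W_v,f_v)\neq0$, where $f_v$ now denotes a standard section. For $v\in S_f$ take its value at $s=0$ in $R^{e(\Pi_v)}$. The Eisenstein series satisfies
\[
E(s,f)=\frac{\zeta_K^*(s-1)\zeta_K^*(2s-1)}{\zeta_K^*(s+2)\zeta_K^*(2s+2)}\,E(-s,\otimes_vM_v^*(s)f_v),
\]
where $\zeta_K^*$ is the completed zeta function. The scalar equals $1$ at $s=0$. Integrate against the cusp form and let $s\to0$. By Lemma \ref{conv} and the description of $M_v^*(0)$,
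\[
\lim_{s\to0}\frac{L^S(\frac12+s)}{L^S(\frac12-s)}=\prod_{v\in S_f}e(\Pi_v).
\]

We now compute the same limit from Shahidi's functional equation and Proposition \ref{gamma}. The representation $\wedge^3\otimes\bchi^{-1}$ is self-dual, and $\Pi_v$ is tempered for $v\in S$, so each local factor at $\frac12$ is the root number. By Lemma \ref{eps}, the root numbers outside $S_f$ equal $1$. So the limit is also $\prod_{v\in S_f}\epsilon(\Pi_v)$.

This gives $e(\pi)=\epsilon(\pi)$ for all unitary supercuspidal $\pi$. In the second case we may then cancel the factors at $v_1$ and get $e(\Pi_{v_0})=\epsilon(\Pi_{v_0})$. Now apply \eqref{e}. Finally, $\Pi_{v_0}$ and $\pi$ have the same multiplicity by (B), and the same sign $\epsilon$ by the proof of Lemma \ref{eps}.
\end{proof}

\section{Proof of Theorem \ref{main}}
By Section 3 we may assume that $F$ is $p$-adic and $\pi$ is tempered. Then $m(\pi)+m(\pi_D)=1$ by (B), and it remains to prove Conjecture \ref{c2}. If some $n_i$ is odd, or if the type is $(2,2,2)$, this follows from (B), (C) and Lemma \ref{eps}. If $\pi$ is basic, it is Theorem \ref{basic}. Six cases remain.

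Below, $\mu$ is a unitary character, and $\sigma,\delta$ are unitary supercuspidal unless stated otherwise. Let $S_n$ be the $n$-dimensional irreducible representation of $\mathrm{SL}_2(\BC)$. For a representation $\rho$ of the Weil group,
\[
\epsilon(\rho\otimes S_n)=\epsilon(\rho)^n\det(-\mathrm{Frob}\mid\rho^I)^{n-1}.
\]
If $\rho$ is orthogonal and $n$ is even, this equals $\det\rho(-1)^{n/2}(-1)^{\langle\rho,1\rangle}$, where $\langle\rho,1\rangle$ is the multiplicity of the trivial representation.

On $\GL_k(D)$, the module $X(\cdot)$ is finite-dimensional and semisimple by \eqref{multD} and (B), or directly by compactness of $D^\times/F^\times$ for the semisimplicity, which is all we need. So $m$ is additive in exact sequences there. We use \cite{Tad} for the constituents of induced representations of $\GL_k(D)$. By \eqref{multD}, $X$ kills any representation induced from a Levi subgroup with a character on a factor $\GL_2(D)$. Hence
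\begin{equation}\label{StD}
X(\St_{2k}(\mu)_D)=\mu^k .
\end{equation}

\textbf{Case 1: $\pi=\delta\times\St_2(\mu)$, with $\delta$ any discrete series of $\GL_4(F)$.} By \eqref{multD} and (D), $m(\pi_D)=1$ exactly when $\rho=\wedge^2\phi_\delta\otimes\mu\chi^{-1}$ has a trivial summand. Such a summand has multiplicity one. Write $\rho=\oplus\rho_n\otimes S_n$, which is orthogonal of determinant $1$. For $n\ge2$ we have $S_n\otimes S_2=S_{n+1}\oplus S_{n-1}$, so this summand contributes $\det\rho_n(-1)^n$ to $\epsilon(\rho\otimes S_2)$. Hence $\epsilon(\pi)=\epsilon(\rho\otimes S_2)=(-1)^{\langle\rho_1,1\rangle}$, as required.

\textbf{Case 2: $\pi=\St_4(\mu)\times\delta$.} Since $\dim\delta_D>1$, \eqref{StD} gives $m(\pi_D)=0$. As $\wedge^2S_4=S_5\oplus S_1$, we have $\epsilon(\pi)=\epsilon(\phi_\delta\otimes\mu^2\chi^{-1})^6=1$.

\textbf{Case 3: $\pi=\St_2(\sigma)\times\delta$, with $\sigma,\delta$ on $\GL_2(F)$.} By \eqref{rel} with $k=2$, the module $X(\sigma\nu^{1/2}\times\sigma\nu^{-1/2})$ has a filtration with two quotients, namely $\sigma\otimes\sigma$ and a principal series. By (E), $X(\Speh(\sigma))$ is a character. The functor $\Hom_{H_0}(\cdot\otimes\delta,\chi)$ is exact and kills characters and principal series. So
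\[
m(\pi)=\dim\Hom_{H_0}(\sigma\otimes\sigma\otimes\delta,\chi).
\]
On the other hand, $\wedge^2(\phi_\sigma\otimes S_2)=\Sym^2\phi_\sigma\oplus(\omega_\sigma\otimes S_3)$, and $\epsilon(\phi_\delta\otimes\omega_\sigma\chi^{-1})$ is a sign. So $\epsilon(\pi)=\epsilon(\phi_\sigma\otimes\phi_\sigma\otimes\phi_\delta\otimes\chi^{-1})$, and (C) applies.

By (B) and (C) we also get $m(\pi_D)=\dim\Hom_{D^\times}(\sigma_D\otimes\sigma_D\otimes\delta_D,\chi)$. By additivity,
\begin{equation}\label{spehD}
\Hom_{D^\times}(X(\Speh(\sigma_D))\otimes\delta_D,\chi)=0 .
\end{equation}

\textbf{Case 4: $\pi=\St_6(\mu)$.} By \eqref{StD}, $m(\pi_D)=1$ exactly when $\mu^3=\chi$. As $\wedge^3S_6=S_{10}\oplus S_6\oplus S_4$, this is also the condition for $\epsilon(\pi)=-1$.

\textbf{Case 5: $\pi=\St_3(\sigma)$, with $\sigma$ on $\GL_2(F)$.} The representation $\pi_D$ occurs once in $\sigma_D\nu\times\sigma_D\times\sigma_D\nu^{-1}$. Every other constituent occurs in $\Speh(\sigma_D)\nu^{\pm1/2}\times\sigma_D\nu^{\mp1}$. By \eqref{multD} and \eqref{spehD}, $m(\pi_D)=\dim\Hom_{D^\times}(\sigma_D^{\otimes3},\chi)$. We have
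\[
\wedge^3(\phi_\sigma\otimes S_3)=\Sym^3\phi_\sigma\oplus\big(\omega_\sigma\phi_\sigma\otimes(S_5\oplus S_3)\big),\qquad\phi_\sigma^{\otimes3}=\Sym^3\phi_\sigma\oplus(\omega_\sigma\phi_\sigma)^{\oplus2}.
\]
Since $\epsilon(\phi_\sigma\otimes\omega_\sigma\chi^{-1})$ is a sign, $\epsilon(\pi)=\epsilon(\phi_\sigma^{\otimes3}\otimes\chi^{-1})$, and (C) applies.

\textbf{Case 6: $\pi=\St_2(\sigma)$, with $\sigma$ on $\GL_3(F)$.} The character $\eta=\omega_\sigma\chi^{-1}$ satisfies $\eta^2=1$, and
\[
\wedge^3\phi_\pi\otimes\chi^{-1}=(\eta\otimes\mathrm{Ad}\,\phi_\sigma\otimes S_2)\oplus(\eta\otimes S_4),
\]
with $\mathrm{Ad}\,\phi_\sigma$ of dimension $8$. The representation $\eta\otimes\mathrm{Ad}\,\phi_\sigma$ has determinant $1$. It has no invariants, because $\sigma$ has no quadratic self-twist. So $\epsilon(\pi)=-1$ exactly when $\eta=1$.

Let $I=\sigma\nu^{1/2}\times\sigma\nu^{-1/2}$. We claim that $m(I)=1$. Lemma \ref{lower} gives $m(I)\geq1$. By \eqref{rel} there are two relevant orbits. For $E=\langle e_1,e_2,e_3\rangle$, the element $\diag(t,t^{-1})$ of $H_0$ acts on the source of \eqref{bruhat} by $|t|^{3+9-8}$, so this orbit contributes nothing.

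For $E=\langle e_2,e_3,f_3\rangle$, the $(U\cap Q_x,\xi)$-coinvariants of $\sigma\otimes\sigma$ are the tensor product of two Kirillov models $\Cc(F^\times)$ for the Borel subgroup of $H_0$. Taking coinvariants under its unipotent radical leaves $\Cc(F^\times)$, on which the torus modulo the center acts by a twist of the regular representation. This orbit contributes $1$, which proves the claim.

By (E) there is an exact sequence
\[
0\to X(\pi)\to X(I)\to\omega_\sigma\circ\det\to0 .
\]
If $\eta\ne1$, the $\chi$-equivariant form on $X(I)$ is nonzero on $X(\pi)$, so $m(\pi)=1$. If $\eta=1$, that form vanishes on $X(\pi)$. In this case every $\chi$-equivariant form on $X(\pi)$ extends to $X(I)$, because $\mathrm{Ext}^1_{\mathrm{PGL}_2(F)}(1,1)=0$. So $m(\pi)=0$. This completes the proof of Theorem \ref{main}. \qed

\end{document}
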